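\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\B}{{\mathbb{P}_+T^*}}
\newcommand{\La}{{\mathcal{L}}}
\newcommand{\tG}{{\widetilde G}}
\newcommand{\tM}{{\widetilde M}}
\newcommand{\disc}{{\mathrm{disc}}}
\newcommand{\osc}{{\mathrm{osc}}}
\newcommand{\id}{{\mathrm{id}}}

\begin{document}

\title{Unbounded norms in contact dynamics\\ without periodic Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and results}

A norm on a group is called {\it conjugation-invariant} if it is constant
on conjugacy classes. Such norms are the same thing as bi-invariant metrics.
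On the identity component of the diffeomorphism group of a closed
3-manifold all of them are bounded \cite{BIP}. Contact rigidity does produce
unbounded ones, but so far it has needed a periodic Reeb flow to do so.
This note shows that periodicity is not necessary, and that for norms
compatible with the contact order, orderability is not sufficient.
Both results come from hyperbolic automorphisms of tori.

Let $M$ be a closed connected cooriented contact manifold, $G$ the identity
component of its contactomorphism group, and $\tG$ the universal cover of
$G$. We identify contactomorphisms with their $\R_+$-equivariant lifts to
the symplectization $SM$, and contact Hamiltonians with functions on $SM$
homogeneous of degree one. A path is {\it positive}, {\it non-negative},
and so on, if its Hamiltonian is. For $f,g\in\tG$ write $f\leq g$ if there
is a non-negative path in $\tG$ from $f$ to $g$. The manifold is
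{\it orderable} if this relation is a partial order \cite{EP}. A norm is
{\it compatible with the order} if $\id\leq f\leq g$ implies
$\|f\|\leq\|g\|$.

Two norms defined on every $M$ are due to Colin and Sandon \cite{CS}.
A path $f_t$ is {\it embedded} if
$$f_s(z)\neq f_t(z)\quad\text{for all } z\in SM \text{ and all } s\neq t,$$
that is, if the Legendrian graphs of the $f_t$ are pairwise
disjoint.\footnote{One may require in addition that the family of graphs be
immersed. Our lower bounds do not use this, and it holds for all the embedded
paths we construct, since they are positive or negative.}
The {\it discriminant norm} $|f|_\disc$ of $f\in\tG$ is the least number of
embedded pieces in a path representing $f$. Next, represent $f$ by a
concatenation of embedded pieces each of which is non-negative or
non-positive, and let $\nu(f)$ be the least possible number of non-negative
pieces. The {\it oscillation norm} is
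$$|f|_\osc=\nu(f)+\nu(f^{-1}).$$
It is non-degenerate exactly when $M$ is orderable, and then it is
compatible with the order. Admitting all paths from the identity to $f$,
whatever their homotopy class, we get the corresponding quantities on $G$.

The first unbounded conjugation-invariant norm in contact geometry was found
by Sandon \cite{S1} for $\R^{2n}\times S^1$, and Zapolsky \cite{Z} treated
$T^*X\times S^1$. Among closed manifolds, unbounded norms are known for
real projective spaces \cite{CS}, lens spaces \cite{GKPS}, certain
prequantizations \cite{BZ,FPR}, and more generally for manifolds which have
a periodic Reeb flow and satisfy an orderability assumption
\cite{FPR,AA,Ar}. In each case the period serves as a unit which
conjugation cannot rescale. On the other hand, the discriminant norm is
bounded for the standard spheres of dimension at least three \cite{CS},
and these are not orderable \cite{EKP}. This leads to the following problem
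(see \cite{CS,FPR} and the survey \cite{S2} for background). To our
knowledge both parts have remained open.

\begin{question}
\label{main}
{\rm (a)} Can $G$ or $\tG$ carry an unbounded conjugation-invariant norm
when $M$ has no periodic Reeb flow?
{\rm (b)} Is the oscillation norm, or at least some conjugation-invariant
norm compatible with the order, unbounded for every orderable $M$?
\end{question}

The answer to (a) is yes in every dimension $2d-1\geq3$. Let
$\La\subset\R^d$ be a lattice, and let $U\cong\Z^{d-1}$ be a group of
diagonal matrices with positive entries and determinant one which preserves
$\La$. For instance, $\La$ can be the ring of integers of a totally real
field of degree $d$, and $U$ the group of totally positive units. For $d=2$
one can take any matrix in $SL(2,\Z)$ of trace greater than 2, written in its
eigenbasis. Put $\T^d=\R^d/\La$, and let $u\in U$ act on $T^*\T^d$ by
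$(q,p)\mapsto(uq,u^{-1}p)$. With $C=\{p_1>0,\dots,p_d>0\}$, the quotient
$$M=(\T^d\times C)/(\R_+\times U)$$
is a closed contact manifold, a $\T^d$-bundle over $\T^{d-1}$. We call it a
{\it cusp}. Such manifolds occur in \cite{Mit,MNW} as boundary components of
Liouville domains. Write $R_t$ for the Reeb flow generated by
$$\rho(p)=d\,(p_1\cdots p_d)^{1/d},$$
with coordinates scaled so that its shortest closed orbit has period one
(see \S3).

\begin{thm}
\label{cusp}
A cusp admits no positive loop of contactomorphisms, and in particular no
periodic Reeb flow. Nevertheless, for every $T>0$,
$$|R_T|_\disc=|R_T|_\osc=\lfloor T\rfloor+1$$
both in $\tG$ and in $G$.
\end{thm}

More can be said about the large-scale geometry of these groups. Let
$\mathcal H$ be the space of smooth $U$-invariant functions on $C$
homogeneous of degree one, with the norm $\|h\|=\max|h|/\rho$. It is a copy
of $C^\infty(\T^{d-1})$ with the uniform norm, and the time-one maps
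$\varphi_h$, $h\in\mathcal H$, form an abelian subgroup.

\begin{cor}
\label{flats}
For every cusp there exists $\kappa>0$ such that
$$\kappa\|h\|\leq|\varphi_h|_\osc\leq2\|h\|+2\quad\text{for all }h\in\mathcal H.$$
Moreover, if $R_T$ with $T>0$ is a product of $N$ time-one maps of isotopies
supported in Darboux balls, then $N>T$. Thus the fragmentation norm is
unbounded.
\end{cor}

The answer to (b) is no, again in every dimension. The space
$\B\T^d$ of cooriented contact elements of the torus is orderable \cite{EP}.

\begin{thm}
\label{torus}
Let $M=\B\T^d$, $d\geq2$. Then $\nu(f)\leq2$, and hence $|f|_\osc\leq4$, for
all $f\in\tG$. Furthermore, every conjugation-invariant norm on $\tG$
compatible with the order is bounded, and every monotone homogeneous
quasimorphism on $\tG$ vanishes.
\end{thm}

The two kinds of behavior can occur on the same 3-manifold. For a
3-dimensional cusp $M$, denote by $M_k$ the result of inserting $k$ layers of
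Giroux torsion along a torus fiber (a model is given in \S2).

\begin{thm}
\label{torsion}
For every $k\geq1$ the contact manifold $M_k$ is orderable, and its
oscillation norm does not exceed $4$.
\end{thm}

Our starting point is Polterovich's paper \cite{P}. There a contactomorphism
of $\B\T^d$ is studied through the flat Lagrangian tori
$\{p=\mathrm{const}\}$ in the symplectization. A hyperbolic action on
cohomology stretches their Liouville classes exponentially, and so forces
{\it dissipation}, the exponential growth of the conformal factor. We use
this stretching in two opposite ways. When the hyperbolic matrix is a
symmetry of $M$, it turns short paths into long ones without changing the
number of embedded pieces. This gives Theorem \ref{torus}, proved in \S2
together with Theorem \ref{torsion}. When the matrices are deck
transformations, the same stretching makes a fixed lattice translation long
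outside a compact range of momenta. That translation can then play the role
of the period, as we explain in \S3. The resulting estimate is proved in \S4
by evaluating a generating function over a flat torus. The use of a positive
central element as a unit goes back to \cite{S1,FPR}, and the generating
function argument adapts those of \cite{Bh,S1,CS}. The new step is to take
the unit from the fundamental group. Some remaining questions are collected
in \S5.

\section{Dissipation and boundedness}

For a homogeneous function $h$ on $SM$ write $\varphi_h^t$ for its flow, and
$\varphi_h\in\tG$ for the class of the path $\varphi_h^t$, $t\in[0,1]$. We
call $h$ {\it short} if it is positive and this path is embedded. Right
translations and conjugations by coorientation-preserving contactomorphisms
preserve both embeddedness and the sign of a path. In particular $\nu$ is
subadditive and conjugation-invariant. The first two lemmas hold on every
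$M$.

\begin{lem}
\label{compare}
Let $f\in\tG$ be generated by a Hamiltonian $F_t$, $t\in[0,1]$. If $F_t<h$
for all $t$, there is a negative path from $\varphi_h$ to $f$. If $F_t>h$,
there is a positive one. If $F_t<h_1+\dots+h_N$, where the $h_i$ are short
and Poisson commute, then $\nu(f)\leq N$.
\end{lem}

\begin{proof}
The path $\varphi_h^{1-t}f_t$ joins $\varphi_h$ to $f$ in $\tG$. Since $h$ is
conserved by its own flow, the Hamiltonian of this path is
$(F_t-h)\circ\varphi_h^{t-1}$. For the last assertion, run through the flows
of $h_1,\dots,h_N$ one after another and then follow the negative path. By
compactness, a negative path splits into finitely many embedded pieces.
\end{proof}

Call an element of $\tG$ {\it local} if it is represented by an isotopy
supported in a Darboux ball. By this we mean the image of a closed round ball
centered at the origin of $(\R^{2n+1},dz-y\,dx)$ under a contact embedding.
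By the fragmentation lemma \cite{Ban}, every element of $\tG$ is a product of
local ones.

\begin{lem}
\label{local}
Let $h>0$. Every local element is conjugate in $\tG$ to an element generated
by a Hamiltonian $F_t$ with $|F_t|<h$.
\end{lem}

\begin{proof}
The maps $(x,y,z)\mapsto(e^{-s}x,e^{-s}y,e^{-2s}z)$, $s\geq0$, send the ball
into itself. They extend to a path in $G$ after we cut off their Hamiltonian
outside the ball. Conjugation by them keeps the support in the ball and
multiplies the uniform norm of a contact Hamiltonian, taken with respect to
$dz-y\,dx$, by $e^{-2s}$.
\end{proof}

On all the manifolds considered below, a function of $p$ alone generates the
flow $(q,p)\mapsto(q+t\nabla h(p),p)$. Such functions Poisson commute. A
positive one is short if and only if $t\nabla h(p)$ is never a lattice vector
for $0<t\leq1$. Note that $\nabla h\neq0$ for positive $h$, because
$\langle p,\nabla h\rangle=h$.

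\medskip
\noindent
{\bf Proof of Theorem \ref{torus}:}
Here $\T^d=\R^d/\Z^d$ and $SM=T^*\T^d\setminus\{p=0\}$. Take a matrix
$A\in GL(d,\Z)$ with no eigenvalues on the unit circle. It defines a
contactomorphism
$$\widehat A(q,p)=((A^T)^{-1}q,Ap).$$
The function $h_0=|p|/2$ is short. Hence so is
$$h_j=h_0\circ\widehat A^{\,j}=|A^jp|/2$$
for every $j\in\Z$, since
$\varphi^t_{h_j}=\widehat A^{-j}\varphi^t_{h_0}\widehat A^{\,j}$.
By hyperbolicity,
$$\min_{|p|=1}\big(h_j(p)+h_{-j}(p)\big)\to\infty\quad\text{as }j\to\infty.$$
Given $f\in\tG$ with Hamiltonian $F_t$, choose $j$ so that
$|F_t|<h_j+h_{-j}$. Lemma \ref{compare} gives $\nu(f)\leq2$. It also gives
\begin{equation}
\label{sandwich}
g^{-1}\leq f\leq g,\qquad\text{where } g=\varphi_{h_j}\varphi_{h_{-j}}.
\end{equation}

Now let $\|\cdot\|$ be a conjugation-invariant norm compatible with the
order. If $b^{-1}\leq a\leq b$, then $\id\leq ba\leq b^2$, and so
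$\|a\|\leq3\|b\|$. By Lemmas \ref{local} and \ref{compare}, every local
element therefore has norm at most $c=3\|\varphi_{h_0}\|$. Write
$\varphi_{h_0}$ as a product of $m$ local elements. Conjugation by
$\widehat A$ takes local elements to local elements, so
$\|\varphi_{h_j}\|\leq mc$ for all $j$. In view of \eqref{sandwich},
$\|f\|\leq6mc$ for all $f$.

Finally, let $\mu$ be a monotone homogeneous quasimorphism, and let $D>0$ be
an upper bound for its defect. Setting $\|f\|=|\mu(f)|+D$ for $f\neq\id$
defines a conjugation-invariant norm compatible with the order. Thus $\mu$ is
bounded, and being homogeneous it vanishes.
\qed

\medskip
We turn to $M_k$. Let $d=2$, and choose the generator $u$ of $U$ for which
$p\mapsto u^{-1}p$ turns the rays of $C$ counterclockwise. Let $P$ be the
universal cover of $\R^2\setminus\{0\}$. Denote by $u_k$ the lift of this map
to $P$ which advances each lift of $C$ by $k$ full counterclockwise turns.
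Then $SM_k$ is the quotient of $\T^2\times P$ by $(q,p)\mapsto(uq,u_kp)$.

\medskip
\noindent
{\bf Proof of Theorem \ref{torsion}:}
Closed orbits of a Reeb flow generated by a function of $p$ lie in the torus
fibers and represent non-zero elements of $\La\subset\pi_1(M_k)$. So none of
them is contractible, and this implies orderability \cite{AFM}.

The components of $\{p_1\neq0\}\subset P$ are half-planes. Since $k\geq1$,
the group generated by $u_k$ permutes them freely, with finitely many orbits.
Hence there is a continuous invariant function $\ell_1$ which on each
half-plane is a positive multiple of $|p_1|$. Define $\ell_2$ in the same way
using $p_2$. Then $\ell_1+\ell_2>0$. Given $f$ with Hamiltonian $F_t$, fix $K$
such that $F_t<K(\ell_1+\ell_2)$.

Near a ray $\{p_1=0\}$ we have $\ell_1=a|p_1|+bp_1$ with $|b|<a$. Take a
smooth convex function $\beta>0$ with $\beta(s)=|s|$ for $|s|\geq1$, and
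replace $|p_1|$ in this formula by
$$\epsilon|p_2|\,\beta\Big(\frac{p_1}{\epsilon|p_2|}\Big).$$
Do this for one ray in each orbit, and extend invariantly. For small
$\epsilon$ we obtain a smooth positive invariant function $h_1\geq\ell_1$. On
a fixed fundamental domain it satisfies
$$|\partial h_1/\partial p_1|\leq c,\qquad|\partial h_1/\partial p_2|\leq c\,\epsilon,$$
with $c$ independent of $\epsilon$.

The coordinate axes contain no non-zero vector of $\La$, for otherwise powers
of $u$ would produce arbitrarily small lattice vectors. Thus, for small
$\epsilon$, the rectangle $[-Kc,Kc]\times[-Kc\epsilon,Kc\epsilon]$ meets $\La$
only at the origin, and $Kh_1$ is short. In the same way we get
$h_2\geq\ell_2$ with $Kh_2$ short. Lemma \ref{compare} yields $\nu(f)\leq2$.
\qed

\section{Cusps and their covers}

From now on $M$ is a cusp. Since $U$ preserves a lattice it is discrete.
So in logarithmic coordinates it acts on $C/\R_+\cong\R^{d-1}$ as a lattice
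of translations.

Consider the product $m_1\cdots m_d$ for vectors $m\in\La$ with positive
coordinates. It attains a minimum, because the vectors for which it is below
a given bound can be moved by $U$ into a bounded set. After a positive
diagonal change of coordinates, the minimum is attained at
$$e=(1,\dots,1)\in\La .$$
This vector is primitive. The coordinates of $\nabla\rho$ are positive and
have product one. Hence $t\nabla\rho(p)\in\La$ with $t>0$ forces $t\geq1$,
and $t=1$ occurs at $p=e$. This is the normalization used in \S1. In
particular, $t\rho$ is short for $0<t<1$.

The lower bounds in \S1 all follow from one estimate. Note that it makes no
assumption on the homotopy class of the path.

\begin{prop}
\label{estimate}
Let $h\in\mathcal H$. Suppose that a path in $G$ from the identity to
$\varphi_h^1$ is a concatenation, in any order, of $N$ embedded pieces and
any number of non-positive pieces. Then
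$$h(p)\leq N\langle e,p\rangle\quad\text{for all }p\in C,$$
and the inequality is strict if $N\geq1$.
\end{prop}

\medskip
\noindent
{\bf Proof of Theorem \ref{cusp}:}
We have $\rho(e)=\langle e,e\rangle$. Apply Proposition \ref{estimate} to
$h=T\rho$ and $p=e$. It shows that $|R_T|_\disc$ and $\nu(R_T)$ exceed $T$.
On the other hand, the path $R_t$, $t\in[0,T]$, splits into
$\lfloor T\rfloor+1$ positive embedded pieces. This gives the matching upper
bounds, as well as $\nu(R_T^{-1})=0$.

Suppose that $l_t$, $t\in\R/\Z$, is a positive loop based at the identity.
For a large integer $j$ the path $R_t\,l_{-jt}$, $t\in[0,1]$, is negative,
because $R_t$ preserves $\rho$. It ends at $R_1$, which contradicts
Proposition \ref{estimate} with $N=0$.
\qed

\medskip
\noindent
{\bf Proof of Corollary \ref{flats}:}
Take $T>\|h\|$ with the same integer part as $\|h\|$. Then $\pm h<T\rho$, and
$T\rho$ is a sum of $\lfloor T\rfloor+1$ equal short functions. So
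Lemma \ref{compare} gives the upper bound.

For the lower bound, fix a compact set of rays whose $U$-translates cover
$C$, and let $\kappa>0$ be the minimum of $\rho(p)/\langle e,p\rangle$ on it.
The function $|h|/\rho$ attains its maximum on this set. Apply
Proposition \ref{estimate} at that point to $h$ or to $-h$.

Lastly, a local element has $\nu\leq1$, by Lemmas \ref{local} and
\ref{compare} applied to $\rho/2$. So a product of $N$ of them has
$\nu\leq N$, while $\nu(R_T)>T$.
\qed

\medskip
To prove Proposition \ref{estimate} we pass to the universal cover
$$\tM=\R^d\times(C/\R_+),$$
whose deck transformations are $(q,[p])\mapsto(uq+m,[u^{-1}p])$ with
$m\in\La$ and $u\in U$. The deck group has trivial center. Indeed, a central
element commutes with all translations, so $u=1$. Then $m$ is fixed by $U$,
so $m=0$.

Let $\tau$ be the translation by $e$, and let
$\pi:\tM\to C/\R_+\cong\R^{d-1}$ be the projection. Lift a Riemannian metric
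from $M$ to $\tM$, and scale it so that $\pi$ is 1-Lipschitz. The next lemma
is where the stretching by $U$ enters.

\begin{lem}
\label{proper}
For every $L$ the set $\{\pi(v)\;|\;v\in\tM,\ \mathrm{dist}(v,\tau v)\leq L\}$
is bounded.
\end{lem}

\begin{proof}
Fix a compact set $K\subset\tM$ whose translates cover $\tM$. Suppose that
$\mathrm{dist}(v,\tau v)\leq L$, and take a deck transformation $\gamma$ with
$\gamma v\in K$. Let $u\in U$ be its linear part. Then
$\gamma\tau\gamma^{-1}$ is the translation by $ue$, and it moves a point of
$K$ by at most $L$. Only finitely many deck transformations do this, and $ue$
determines $u$. So $\pi(v)$ lies in one of finitely many translates of
$\pi(K)$.
\end{proof}

Let $f_t$, $t\in[0,1]$, be a path as in Proposition \ref{estimate}. After a
reparametrization we may assume that it is smooth. Lift it to a path
$\tilde f_t$ on $\tM$ starting at the identity. Both $\tilde f_1$ and the map
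\begin{equation}
\label{end}
(q,p)\mapsto(q+\nabla h(p),p)
\end{equation}
cover $\varphi_h^1$ and commute with the deck group. They therefore differ by
a central deck transformation, so they coincide.

\begin{lem}
\label{cutoff}
Given $p_*\in C$, there is a contact isotopy $g_t$ of $\tM$ which starts at
the identity, commutes with $\La$, is supported over a compact subset of
$C/\R_+$, and has the following properties.
\begin{itemize}
\item[{\rm(i)}] It is non-positive on every time interval on which $f_t$ is.
\item[{\rm(ii)}] If $f_t$ is embedded on $[a,b]$, then $g_t(z)\neq\tau g_a(z)$
for all $z\in S\tM$ and $t\in[a,b]$.
\item[{\rm(iii)}] Near every point $v$ with $\pi(g_1(v))=[p_*]$, the map
$g_1$ is given by \eqref{end}.
\end{itemize}
\end{lem}

\begin{proof}
Let $F_t$ be the Hamiltonian of $\tilde f_t$. For a smooth compactly
supported function $\chi:\R^{d-1}\to[0,1]$ with $|d\chi|\leq1$, let $g_t$ be
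generated by $(\chi\circ\pi)F_t$. This gives (i). A contact vector field
depends linearly on the 1-jet of its Hamiltonian, and $F_t$ comes from the
closed manifold $M$. Hence there is a constant $L$, {\it independent of
$\chi$}, which bounds the speed of all trajectories of $g_t$ in $\tM$.

Let $Z\subset\R^{d-1}$ be the bounded set of Lemma \ref{proper} for this $L$,
together with the point $[p_*]$. Choose $\chi$ equal to 1 on the
$(L+1)$-neighborhood of $Z$. Then every trajectory of $g_t$, $t\in[0,1]$,
which at some moment lies over $Z$ is a trajectory of $\tilde f_t$. The same
is true of nearby trajectories and of their lifts to $S\tM$. This proves
(iii).

If $g_t(z)=\tau g_a(z)$, then $t\neq a$, and at time $a$ the trajectory lies
over $Z$ by the definition of $Z$. So it is a trajectory of the original
isotopy. Its projection to $SM$ takes the same value at times $a$ and $t$,
contrary to embeddedness. This proves (ii).
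\end{proof}

\section{Using generating functions}

We first list the facts that we need. Let $B$ be a closed connected manifold.
A function $S:B\times\R^r\to\R$ is {\it quadratic at infinity} if it differs
from a non-degenerate quadratic form in the second variable $\zeta$ by a
function which is bounded together with its differential. When $0$ is a
regular value of $\partial_\zeta S$, it {\it generates} the Legendrian
$$\{(b,\partial_bS,S)\;|\;\partial_\zeta S=0\}\subset J^1B.$$
For large $a$, the $\Z_2$-homology of the pair $(\{S\leq a\},\{S\leq-a\})$ is
that of $B$, up to a shift of degree. Denote by $c(S)$ the minimax value of
the class which corresponds to $[B]$. Put
$$(S\ominus S')(b,\zeta,\zeta')=S(b,\zeta)-S'(b,\zeta').$$

\medskip
\noindent
{\bf 4.1 (Chaperon \cite{Cha}, Chekanov \cite{Che}).} Every Legendrian
isotopy $\Gamma_t\subset J^1B$, $t\in[0,1]$, starting at the zero section is
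generated by a smooth family $S_t$ of functions which agree with a fixed
non-degenerate quadratic form outside a fixed compact set.

\medskip
\noindent
{\bf 4.2 (\cite{V}).} The number $c(S)$ is a critical value of $S$. It
depends continuously on $S$ in the uniform norm.

\medskip
\noindent
{\bf 4.3 (\cite{V}).} $c(S)-c(S')\leq c(S\ominus S')$. In cohomological
notation $c(S)=c(\mu,S)$, where $\mu$ is the top class of $B$. The statement
combines Viterbo's inequality $c(\mu,S\ominus S')\geq c(\mu,S)+c(1,-S')$ with
the duality $c(1,-S')=-c(\mu,S')$.

\medskip
\noindent
{\bf 4.4.} For every $b\in B$, some critical value of $S(b,\cdot)$ is at most
$c(S)$. Indeed, intersection with the fiber over $b$ takes the class
corresponding to $[B]$ to the generator of the relative homology of the
fiber. So the minimax value of $S(b,\cdot)$ does not exceed $c(S)$.

\medskip
\noindent
{\bf 4.5 (see \cite{V,Bh,CN}).} If the contact form of $J^1B$ is
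non-positive on the velocity of $\Gamma_t$ during some time interval, then
$c(S_t)$ is non-increasing on that interval. The hypothesis says that
$\partial_tS_t\leq0$ wherever $\partial_\zeta S_t=0$.

\medskip
Next we put $\tM$ in a standard form. Let $n=d-1$. Since $e$ is primitive,
$\La=\La'\oplus\Z e$. Write $q=x+ze$, where $x$ lies in the span of $\La'$,
which we identify with $\R^n$. Represent each ray of $C$ by the covector with
$\langle e,p\rangle=1$. Then
$$p\,dq=dz-y\,dx,$$
where $y$ is minus the restriction of $p$ to $\R^n$. Thus $\tM$ becomes the
open subset of the standard contact $\R^{2n+1}$ on which $y$ belongs to a
certain open simplex, and $\tau$ becomes the shift $z\mapsto z+1$.

Let $g(x,y,z)=(X,Y,Z)$ be a contactomorphism of $\R^{2n+1}$ which multiplies
$dz-y\,dx$ by $\exp\theta$. Following Bhupal \cite{Bh}, consider its graph
$\Gamma(g)\subset J^1\R^{2n+1}$. It consists of the points $(b,\eta,w)$ with
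\begin{gather*}
b=(x,Y,z),\qquad \eta=(Y-y\exp\theta,\ x-X,\ \exp\theta-1),\\
w=Z-z+Y\cdot(x-X).
\end{gather*}
Viewed as a map of the independent variables $(x,y,z,X,Y,Z,\theta)$, these
formulas define an open embedding, and
\begin{equation}
\label{form}
dw-\eta\,db=(dZ-Y\,dX)-\exp\theta\,(dz-y\,dx).
\end{equation}
So $\Gamma(g)$ is an embedded Legendrian submanifold. Raising $w$ by one
amounts to raising $Z$ by one and leaving the other variables unchanged.

\medskip
\noindent
{\bf Proof of Proposition \ref{estimate}:}
Fix $p_*\in C$ with $\langle e,p_*\rangle=1$, and let $y_*$ be the
corresponding value of $y$. Take the isotopy $g_t$ of Lemma \ref{cutoff} and
extend it by the identity to $\R^{2n+1}$. The graphs $\Gamma(g_t)$ are
invariant under translations of $(x,z)$ by $\La$. They coincide with the zero
section when $Y$ lies outside a compact set. Hence they define a Legendrian
isotopy $\Gamma_t$ of the zero section in $J^1B$, where
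$$B=\T^d\times S^n$$
and $S^n$ is the one-point compactification of the $Y$-space. Let $S_t$ be
given by 4.1. All critical values of $S_0$ and of $S_0\ominus S_0$ vanish, so
$c(S_0)=c(S_0\ominus S_0)=0$. We follow $c(S_t)$ along the path.

On a non-positive piece, formula \eqref{form} and Lemma \ref{cutoff}(i) show
that 4.5 applies. So $c(S_t)$ does not increase.

On an embedded piece $[a,a']$ we claim that
\begin{equation}
\label{step}
c(S_{a'})<c(S_a)+1.
\end{equation}
Consider the continuous function $\delta(s,t)=c(S_t\ominus S_s)$. If
$\delta(s,t)=1$, then by 4.2 some point of $\Gamma_t$ is obtained from a point
of $\Gamma_s$ by raising $w$ by one. Choose lifts of these two points with the
same $b\in\R^{2n+1}$. We find a point at which $g_t$ and $\tau g_s$ have the
same value and the same conformal factor. This point lies in $\tM$, since
elsewhere $g_t$ and $g_s$ are the identity. In other words,
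$g_t=\tau g_s$ at some point of $S\tM$. This is impossible for $s=t$, and by
Lemma \ref{cutoff}(ii) it is impossible for $s=a$ and $t\in[a,a']$.

Now move from $(0,0)$ along the diagonal to $(a,a)$, and then straight to
$(a,a')$. The function $\delta$ starts at $0$ and never takes the value $1$.
Hence $\delta(a,a')<1$, and \eqref{step} follows from 4.3.

Adding up over all the pieces, we get $c(S_1)\leq N$, with strict inequality
if $N\geq1$.

It remains to bound $c(S_1)$ from below. Take a point $b\in B$ on the flat
torus $\T^d\times\{y_*\}$. By Lemma \ref{cutoff}(iii), every point of
$\Gamma_1$ over $b$ comes from the map \eqref{end}. For that map $Y=y=y_*$
and
$$w=(Z-z)-y_*\cdot(X-x)=\langle p_*,\nabla h(p_*)\rangle=h(p_*).$$
Thus every critical value of $S_1(b,\cdot)$ equals $h(p_*)$, and 4.4 gives
$h(p_*)\leq c(S_1)$. Since $p_*$ was arbitrary, the proposition follows by
homogeneity.
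\qed

\section{Discussion and open problems}

The difference between Theorems \ref{cusp} and \ref{torus} can be read off
from the set of momenta. On a cusp they fill a cone which contains no line.
A lattice vector is then positive on all of them, and the corresponding
deck transformation is positive and commutes with every lifted isotopy. On
$\B\T^d$ and on $M_k$ the momenta point in all directions and no such vector
exists. Instead there are positive flows which travel arbitrarily far along
irrational directions without closing up, and two of them together dominate
everything.

Theorem \ref{torus} does not decide whether the {\it discriminant} norm of
$\B\T^d$ is bounded, since it controls only norms compatible with the order.
We can show that the linear growth in Theorem \ref{cusp} fails there.

\begin{prop}
\label{sublinear}
The geodesic flow $R_t$ of the flat torus $\R^d/\Z^d$, $d\geq2$, satisfies
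$|R_T|_\disc/T\to0$ as $T\to\infty$.
\end{prop}

\begin{proof}
Fix $\delta\in(0,1)$. The function $(1-\delta)|p|$ is a multiple of the
average of $|\langle v,p\rangle|$ over unit vectors $v$. So it is a locally
uniform limit of finite sums $\sum|\langle v_i,p\rangle|$ in which no line
$\R v_i$ contains a non-zero lattice vector. Put
$$h_i=\big(\langle v_i,p\rangle^2+\epsilon^2|p|^2\big)^{1/2}.$$
When convex functions converge to a function which is $C^1$ on an open set,
their gradients converge uniformly on compact subsets of that set. We can
therefore fix $v_1,\dots,v_N$ so that, for all small $\epsilon$, the
remainder $r=|p|-\sum h_i$ is positive and satisfies $|\nabla r|<2\delta$.

The gradient of $h_i$ lies within $\epsilon$ of the segment $[-v_i,v_i]$.
So for a given $T$ all the $Th_i$ are short once $\epsilon$ is small enough.
Also, $Tr$ is a sum of $\lfloor2\delta T\rfloor+1$ equal short functions.
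Hence $|R_T|_\disc\leq N+2\delta T+1$, where $N$ depends only on $\delta$.
\end{proof}

Neither of our two mechanisms applies as it stands to the cosphere bundle of
a hyperbolic surface, and we do not know whether its oscillation norm is
bounded. Nor do we know whether the group $G$ of a cusp carries a non-zero
homogeneous quasimorphism. The most immediate problem left by this note is
the following.

\begin{question}
Is the discriminant norm of $\B\T^d$ bounded? More generally, is every order
interval in $\tG$ bounded in every conjugation-invariant norm?
\end{question}

\end{document}
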